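\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\op}{\mathrm{op}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem{question}{Question}

\begin{document}
\title{Detection of relabeled matrices in high dimensions:
characterization, monotonicity, adaptation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A pattern hidden in a noisy matrix or network is typically specified only up to
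a relabeling of the vertices, and detection thresholds have mostly been derived
one pattern at a time. We derive them for \emph{every} symmetric $n\times n$
signal in Gaussian noise, with arbitrary signs and weights. Six explicit
functionals of the signal determine the smallest detectable amplitude up to a
factor of order $\sqrt{\log n}$, and up to a constant for localized signals.
Restricting two of the functionals to small vertex sets gives the threshold of
polynomial tests of every degree. The same formula determines, up to a
logarithmic factor, when an arbitrary planted subgraph can be detected in a
sparse random graph with comparable edge probabilities, and when a block model
with any number of communities can be distinguished from $G(n,1/2)$. One test
running in nearly linear time competes with all polynomials of logarithmic
degree, whereas competing with all tests costs a factor of about $n^{1/6}$ in
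amplitude. The lower bounds follow from a new moment inequality for doubly
indexed permutation statistics.
\end{abstract}

\section{Introduction}

Many testing problems for matrices and networks ask whether a pattern is present
without saying where it is. Much is known for particular patterns: see
\cite{bi} and \cite{mawu} [submatrices]; \cite{acv} [dense subgraphs]; \cite{ck}
[bipartite communities]; \cite{br} and \cite{dkwb} [sparse rank-one signals]; and
\cite{abdl} and \cite{cpr} [combinatorial families]. These works show that the
best test changes with the pattern, and that fast tests can need a much stronger
signal than exhaustive search.

More recent work seeks a theory for all patterns at once. \cite{yzz} ask when a
polynomial of given degree detects an arbitrary planted subgraph. They answer
this for constant degree and dense graphs, where counting stars is optimal, and
show that this answer fails once the degree grows or the graph becomes sparse.
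\cite{eh} obtain statistical and low-degree thresholds for any planted subgraph
in the dense regime. In the sparse regime their bounds match for many subgraphs,
but a matching result for all subgraphs is not obtained. \cite{bb} allow signals
of both signs and ask whether a small set of statistics decides computational or
information-theoretic indistinguishability from $G(n,1/2)$. They treat several
classes of block models at degree $o(\log n/\log\log n)$, and describe
logarithmic degree as a challenge. To our knowledge, the following questions
have remained open:
\begin{itemize}
\item How strong must a given signal, with arbitrary signs and weights, be for
some test to detect it?
\item How does this threshold change if the test has to be a polynomial of a
prescribed, possibly large, degree?
\item In a sparse graph, do the edge count, the maximum degree and the scan
statistic suffice for \emph{every} planted subgraph?
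\item Can these thresholds be reached without knowing the signal?
\end{itemize}

Our tests draw on the study of $p$-norm based tests for a Gaussian vector
in \cite{kp}. They found that, for $2\le p<\infty$, consistency against
$\theta\in\R^d$ is equivalent to
$d^{-1/2}\max(\|\theta\|_2^2,\|\theta\|_p^p)\to\infty$: the bulk of the
coordinates matters only through its Euclidean size, while a few large
coordinates act separately. They also showed that an exponent of order $\log d$
covers the supremum-norm based test, and that a growing combination of norm based
tests dominates all of them. Our lower bound resembles their criterion in that it
divides the vertices into a bulk, which contributes only through second moments,
and a small exceptional set. Our tests are $p$-norm based tests whose exponent is
the logarithm of the number of statistics being combined.

\subsection{Contributions}

\begin{itemize}
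\item \emph{Characterization}: Six functionals give the detection threshold of
every signal in Gaussian noise, both among all tests and among polynomials of
each degree (Theorem~\ref{thm:main}). The upper and lower bounds on the amplitude
differ by a factor $O(\sqrt{\log n})$, and only by a constant when the signal is
localized. For nonnegative signals three functionals suffice, which answers the
third question whenever planted and ambient edge probabilities are comparable
(Theorem~\ref{thm:planted}). We also answer the information-theoretic question of
\cite{bb}, up to a logarithmic factor, for block models with prescribed community
sizes (Theorem~\ref{thm:sbm}).
\item \emph{Monotonicity}: The degree enters only through the size of the vertex
sets in two of the functionals. Multiplying this size by $K$ improves the
amplitude by at most a factor $\sqrt{2K}$ (Proposition~\ref{prop:mono}).
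\item \emph{Adaptation}: A combination of six norm based tests, which uses no
knowledge of the signal, is within a factor $O(\log n)$ of every polynomial of
degree $O(\log n)$ (Theorem~\ref{thm:dom}). Relative to all tests, the price of
not knowing the signal is $n^{1/6}$, up to logarithmic factors
(Theorem~\ref{thm:price}).
\end{itemize}

\section{Framework}

\subsection{Model and testing problem}

Let $n\ge3$, and let $\Theta$ be a real symmetric $n\times n$ matrix with zero
diagonal. For a permutation $\pi$ of $[n]=\{1,\dots,n\}$ put
$\Theta^\pi_{ij}=\Theta_{\pi(i)\pi(j)}$. We observe a symmetric matrix $Y$ with
zero diagonal, whose entries above the diagonal are independent normal variables
with variance one. The testing problem is
\begin{equation}\label{eq:problem}
H_0:\ \E Y=0\qquad\text{against}\qquad H_1:\ \E Y=\Theta^\pi\text{ for some }\pi.
\end{equation}
We write $\P_0$ and $\P_{\Theta^\pi}$ for the corresponding laws, and
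$\bar\P_\Theta$ for the average of $\P_{\Theta^\pi}$ over all $\pi$. Random graphs
are treated in Section~\ref{sec:graphs}.

The vector of ones is $\one$, the $i$th row of $\Theta$ is $\Theta_i$, and
$\Theta_{ST}$ is the submatrix with rows $S$ and columns $T$. The Frobenius and
operator norms are $\|\cdot\|_F$ and $\|\cdot\|_{\op}$, and
$\|X\|_{L^m}=(\E|X|^m)^{1/m}$. The letters $c,C$ denote positive universal
constants that may change between occurrences.

\subsection{Tests, consistency, and degree}

A sequence of tests is \emph{consistent} against an array $\{\Theta_n\}$ if its
size tends to $0$ and its minimal power over the relabelings of $\Theta_n$ tends
to $1$. Unless stated otherwise, the tests may depend on $\Theta_n$. The array is
\emph{undetectable} if the total variation distance between $\P_0$ and
$\bar\P_{\Theta_n}$ tends to $0$.

Following \cite{hopkins} and \cite{kwb}, we measure the power of polynomials by
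the \emph{advantage}
\[
\Adv_d(\Theta)=\sup\Big\{\frac{|\bar\E_\Theta F-\E_0F|}{\sqrt{\Var_0F}}:\
F\text{ a nonconstant polynomial in }Y,\ \deg F\le d\Big\}.
\]
Its limit $\Adv_\infty$ is the square root of the $\chi^2$-divergence of
$\bar\P_\Theta$ from $\P_0$. Hence $\Adv_\infty\to0$ implies undetectability. For
finite $d$, a small advantage is a statement about polynomials only. It is not a
lower bound on running time, cf.~\cite{mao}.

\subsection{Norm based tests}

Given polynomials $f_1,\dots,f_M$ in $Y$ and an even integer $p$, a \emph{norm
based test} rejects when $\|(f_1,\dots,f_M)\|_p$ reaches a critical value. It
thus thresholds the polynomial $\sum_jf_j^p$, whose degree we call the degree of
the test.

\section{Detection thresholds of arbitrary signals}

\subsection{Characterization}

Four of our functionals involve the entire matrix:
\[
a_1=\frac{|\one^\top\Theta\one|}{n},\qquad
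a_2=\frac{\|\Theta\one\|_2}{n^{3/4}},\qquad
a_3=\frac{\|\Theta\one\|_\infty}{n^{1/2}},\qquad
a_4=\frac{\|\Theta\|_F}{n^{1/2}}.
\]
The other two look for a dense principal submatrix, of $\Theta$ and of its Gram
matrix $\Theta^2$, respectively. For an integer $D\ge1$ let
\[
b_D=\max_{1\le|S|\le D}\frac{\|\Theta_{SS}\|_F}{|S|^{1/2}},\qquad
g_D=\max_{1\le|S|\le D}\frac{\|(\Theta^2)_{SS}\|_F^{1/2}}{(n|S|)^{1/4}}.
\]
All six are homogeneous of degree one in $\Theta$. Note that
$b_2=\max_{i,j}|\Theta_{ij}|$ and $g_1=n^{-1/4}\max_i\|\Theta_i\|_2$. Finally set
\[
\bar a_D=\max(a_1,a_2,a_3,a_4,g_D),\qquad \rho_D=\max(\bar a_D,b_D).
\]

\begin{theorem}\label{thm:main}
There are universal constants $c,C>0$ such that the following holds for all $n$,
$\Theta$ and $D\ge2$.
\begin{enumerate}
\item If $\eta\in(0,c]$, $\bar a_D\le\eta$ and $b_D^2\le c\log(1/\eta)$, then
\[
\Adv_{D\log(1/\eta)}(\Theta)\le C\bar a_D.
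\]
If these conditions hold for $D=n$, then $\Adv_\infty(\Theta)\le C\bar a_n$.
\item If $\rho_D\ge C\sqrt{\log n}$, then there is a norm based test of degree at
most $CD\log n$ with size at most $n^{-4}$ and power at least $1-C/\log n$
against every relabeling of $\Theta$. It takes $n^{O(D)}$ arithmetic operations.
For large $n$, moreover, $\Adv_{CD\log n}(\Theta)\ge n^4/4$.
\end{enumerate}
\end{theorem}

For $D=n$ the theorem describes the arrays that can be detected at all.

\begin{corollary}\label{cor:it}
If $\rho_n(\Theta_n)\to0$, the array $\{\Theta_n\}$ is undetectable. If
$\rho_n(\Theta_n)\ge C\sqrt{\log n}$, it admits a consistent test. If
$\bar a_n(\Theta_n)\le n^{-\delta}$ for some $\delta>0$, the array is undetectable
already when $b_n^2\le c\delta\log n$.
\end{corollary}

Thus the critical value of $t$ for the signal $t\Theta$ lies between constant
multiples of $1/\rho_n(\Theta)$ and $\sqrt{\log n}/\rho_n(\Theta)$. Call $\Theta$
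\emph{localized} if $\bar a_D\le n^{-\delta}b_D$ for a fixed $\delta>0$. For such
signals the two parts of Theorem~\ref{thm:main} agree up to constants depending on
$\delta$, in the amplitude $\sqrt{\log n}/b_D$ as well as in the degree $D\log n$.

\begin{example}
Both ends of the logarithmic window occur. If all off-diagonal entries equal
$\beta$, then $\rho_n\asymp\beta n$, and the sum of the entries detects $\Theta$
whenever $\rho_n\to\infty$. If only $\Theta_{12}=\Theta_{21}=\beta$ is nonzero,
then $\Theta$ is localized and detection requires $\rho_n\ge c\sqrt{\log n}$.
\end{example}

\subsection{Monotonicity in the degree}

\begin{proposition}\label{prop:mono}
For $2\le D\le D'$,
\[
b_D\le b_{D'}\le(2D'/D)^{1/2}b_D,\qquad g_D\le g_{D'}\le(2D'/D)^{1/4}g_D.
\]
In particular, $\rho_D\le\sqrt D\rho_2$.
\end{proposition}

Both rates are attained up to constants. For a clique on $k$ vertices with weight$\beta$ we have $b_D^2\asymp\beta^2\min(D,k)$. This is the trade-off studied for
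sparse principal components by \cite{dkwb}. The next example attains the second
rate, and shows that $g_D$ cannot be omitted.

\begin{example}
Let $|S|=s\le\sqrt n$, and let $x\in\{\pm1\}^n$ sum to zero on $S$ and on $S^c$.
Put $\Theta_{ij}=\beta x_ix_j$ if exactly one of $i,j$ lies in $S$, and
$\Theta_{ij}=0$ otherwise. Then $a_1=a_2=a_3=0$, the squares of $a_4$ and $b_D$ are
$O(\beta^2s)$, and $g_D^2\asymp\beta^2\sqrt{n\min(D,s)}$. For $s\asymp\sqrt n$ and
up to logarithmic factors, polynomials of logarithmic degree need
$\beta^2\approx n^{-1/2}$, whereas $\beta^2\approx n^{-3/4}$ is detectable. No
principal submatrix of $\Theta$ is dense at that amplitude.
\end{example}

\subsection{A moment inequality}

Part~1 of Theorem~\ref{thm:main} rests on the following bound for the overlap of
$\Theta$ with a uniformly random relabeling,
\[
X=\sum_{i<j}\Theta_{ij}\Theta_{\pi(i)\pi(j)}.
\]

\begin{theorem}\label{thm:moment}
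For all $D\ge2$, $\lambda\ge1$ and integers $1\le m\le6\lambda D$,
\[
\|X\|_{L^m}\le Cm\Big(e^{3\lambda}\bar a_D^2+\frac{b_D^2}{\lambda}\Big).
\]
Furthermore, $\|X\|_{L^2}\le C\bar a_D^2$.
\end{theorem}

The closest classical result is the inequality of \cite{glz} for $U$-statistics
in independent variables. Its terms of order $m^{3/2}$ and $m^2$ grow too quickly
to control the exponential moment of $X$. Here they are replaced by $g_D$ and
$b_D$, which exploits the fact that a permutation uses each vertex once. Setting
aside a few exceptional summands is a technique from the theory of sums of
independent vectors, see \cite{lt} and \cite{tal}. We apply it to both indices of
$X$.

\section{Planted subgraphs and block models}\label{sec:graphs}

Now let the null hypothesis be $G(n,q)$, where $q\in(0,1/2]$ may depend on $n$.
Under the alternative, the edges are independent with probabilities
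$P_{\pi(i)\pi(j)}$. For $i\ne j$ put
\[
Y_{ij}=\frac{\one\{ij\text{ is an edge}\}-q}{\sqrt{q(1-q)}},\qquad
\Theta_{ij}=\frac{P_{ij}-q}{\sqrt{q(1-q)}},
\]
so that the hypotheses again have the form~\eqref{eq:problem}. Part~1 of
Theorem~\ref{thm:main} holds without change in this model, for every $q$ and $P$
(see Section~\ref{app:lower}). We show that it is tight in two settings.

\begin{theorem}\label{thm:planted}
Suppose that $P_{ij}\ge q$ for all $i\neq j$. Let $a=\max(a_1,a_3)$ and $D\ge2$.
\begin{enumerate}
\item If $\eta\in(0,c]$, $a\le\eta$ and $b_D^2\le c\log(1/\eta)$, then
$\Adv_{D\log(1/\eta)/5}\le C\eta^{1/5}$. If these conditions hold for $D=n$, then
$\Adv_\infty\le C\eta^{1/5}$.
\item If also $P_{ij}\le Lq$ for all $i\ne j$, and
$\max(a,b_D)\ge C_L\sqrt{\log n}$, then the conclusion of Part~2 of
Theorem~\ref{thm:main} holds with constants depending only on $L$.
\end{enumerate}
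\end{theorem}

For instance, plant any graph $\Gamma$ by raising the probability of its edges
from $q$ to $q'\le Lq$. Write $\chi^2=(q'-q)^2/(q(1-q))$, and let $e(S)$ be the
number of edges of $\Gamma$ inside $S$. Then $\max(a,b_D)^2$ is of the order of
\begin{equation}\label{eq:three}
\chi^2\max\Big\{\frac{|E(\Gamma)|^2}{n^2},\ \frac{\max\deg(\Gamma)^2}{n},\
\max_{1\le|S|\le D}\frac{e(S)}{|S|}\Big\}.
\end{equation}
For $D=n$ these are the three quantities that \cite{eh} identified in the dense
regime. Theorem~\ref{thm:planted} shows that they govern every $\Gamma$ in the
sparse regime too: detection is impossible if \eqref{eq:three} tends to $0$, and
possible if it exceeds $C_L\log n$. The theorem also covers weighted graphs and
all intermediate degrees.

In a block model the signal can have both signs, and the Gram matrix is needed.

\begin{theorem}\label{thm:sbm}
Let $q=1/2$ and $\Theta_{ij}=Q_{x_ix_j}$ for $i\ne j$, where $Q$ is a symmetric
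matrix with entries in $[-1,1]$ and every label occurring in $(x_1,\dots,x_n)$
occurs at least twice. The number of communities, their sizes and $Q$ may depend
on $n$ arbitrarily. Then Corollary~\ref{cor:it} holds in the graph model.
\end{theorem}

Since $a_4\le b_n$, five functionals decide whether such a block model can be
distinguished from $G(n,1/2)$. We do not claim a matching upper bound at finite
degree for signed block models, because $Y_{ij}^2=1$ carries no information there.

\section{Tests that do not know the signal}

We return to Gaussian noise. The tests in Theorem~\ref{thm:main} use submatrices
of $\Theta$ and $\Theta^2$ as templates, which leads to the following question.

\begin{question}\label{q:adapt}
Is there one test that attains the thresholds of Theorem~\ref{thm:main} for all
$\Theta$ simultaneously, up to logarithmic factors?
\end{question}

At polylogarithmic degree the answer is yes. Let $\psi_n$ reject if one of six
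norm based tests rejects, each with exponent $2\lceil\log n\rceil$. After
centering and scaling, these are based on the total sum $\one^\top Y\one$, on
$\|Y\one\|_2^2$, on $\|Y\|_F^2$, on the vector of row sums, on the vector of
squared row norms, and on the vector of all entries. The normalizations are given
in Section~\ref{app:adapt}.

\begin{theorem}\label{thm:dom}
The test $\psi_n$ has size at most $6n^{-4}$ and takes $O(n^2\log n)$ arithmetic
operations. It is consistent against every array with
$\rho_2(\Theta_n)\ge C\sqrt{\log n}$. Consequently, if
$\Adv_{D_n}(\Theta_n)\ge1$ for integers $D_n\ge2$, then $\psi_n$ is consistent
against $\{C\sqrt{D_n\log n}\,\Theta_n\}$.
\end{theorem}

Without a restriction on the degree, the answer to Question~\ref{q:adapt} is no,
and the loss can be determined.

\begin{theorem}\label{thm:price}
\begin{enumerate}
\item There is a sequence of tests, not depending on the signal, that is
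consistent against every array with $\rho_n(\Theta_n)\ge Cn^{1/6}\sqrt{\log n}$.
\item For $n\ge8$, $\delta\in(0,1]$ and every test $\varphi$, there is a $\Theta$
with $\rho_n(\Theta)\ge\delta n^{1/6}/2$ and
$\E_\Theta\varphi\le\E_0\varphi+\delta^2$.
\end{enumerate}
\end{theorem}

\section{Conclusion}

For a matrix in Gaussian noise that is known up to relabeling, detectability is
decided by the total sum, two norms of the row sums, the Frobenius norm, and the
densest principal submatrices of the matrix and of its square. Limiting the size
of these submatrices has the same effect as limiting the degree of the test. We
have not located the threshold inside the logarithmic window for signals that are
not localized. Nor do our upper bounds cover planted edges that are much more
likely than the ambient ones.

\appendix
\begin{center}\Large Appendix\end{center}

Appendix~\ref{app:main} derives all other results from Theorem~\ref{thm:moment}.
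That theorem is proved in Appendix~\ref{app:moment}, which uses only
Proposition~\ref{prop:mono} from Appendix~\ref{app:main}.

\section{Proofs of the results on testing}\label{app:main}

\subsection{Proof of Proposition~\ref{prop:mono}}

Let $|U|=u$ with $D<u\le D'$, and let $S$ be a uniformly random $D$-subset of $U$.
Every pair $(i,j)\in U^2$ lies in $S^2$ with probability at least $D^2/(2u^2)$.
Hence, for any matrix $H$,
\[
\frac{\|H_{UU}\|_F^2}{u}\le\frac{2u}{D}\max_{|S|=D}\frac{\|H_{SS}\|_F^2}{D}.
\]
Apply this to $H=\Theta$ and $H=\Theta^2$. \qed

\subsection{Proof of Theorem~\ref{thm:main}, Part 1, and of
Corollary~\ref{cor:it}}\label{app:lower}

Write $y=(Y_{ij})_{i<j}$ and $\theta^\pi=(\Theta^\pi_{ij})_{i<j}$. The Hermite
polynomials $H_\nu(y)$ are orthogonal under $\P_0$, have second moment $\nu!$, and
have mean $(\theta^\pi)^\nu$ under $\P_{\Theta^\pi}$. As in \cite{kwb}, it follows
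that
\begin{equation}\label{eq:adv}
\Adv_d^2=\sum_{1\le|\nu|\le d}\frac{(\E_\pi(\theta^\pi)^\nu)^2}{\nu!}
=\sum_{1\le m\le d}\frac{\E X^m}{m!}.
\end{equation}
In the graph model, the multilinear monomials in $y$ form an orthonormal basis
under $\P_0$. There $\Adv_d^2$ is the first sum in \eqref{eq:adv} restricted to
multi-indices with entries in $\{0,1\}$. The bound below therefore covers both
models.

Let $C_0$ be the constant in Theorem~\ref{thm:moment}, and take $c\le e^{-3}$ with
$8eC_0c\le1/2$. Put $\lambda=\frac13\log(1/\eta)\ge1$. Then
$e^{3\lambda}\bar a_D^2\le c$ and $b_D^2/\lambda\le3c$, so that
$\|X\|_{L^m}\le4C_0cm$ for $m\le2D\log(1/\eta)$. For
$2\le m\le D\log(1/\eta)$, the Cauchy--Schwarz inequality gives
\[
\frac{\E|X|^m}{m!}\le\frac{\|X\|_{L^2}\|X\|_{L^{2m-2}}^{m-1}}{m!}
\le C_0\bar a_D^2\frac{(8C_0cm)^{m-1}}{m!}\le eC_0\bar a_D^2\,2^{-(m-1)}.
\]
The last bound also holds for $m=1$, and summation proves the first claim. The
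functionals do not depend on $D$ once $D\ge n$, so the second claim follows on
letting $D\to\infty$.

The two lower bounds in Corollary~\ref{cor:it} follow with $\eta=c$ and
$\eta=n^{-\delta}$, respectively. Its upper bound is Part~2 with $D=n$. \qed

\subsection{Proof of Theorem~\ref{thm:main}, Part 2}

For $s\in[n]$, a \emph{family of order $s$} is a collection of at most $n^{2s}$
statistics of one of two kinds:
\begin{itemize}
\item \emph{linear}: $f=w^\top y$ with $\|w\|_2\le4/\sqrt s$; here we put
$\ell=\sqrt{\log n}$;
\item \emph{quadratic}: $f=y^\top Gy-\tr G$ with $G$ positive semidefinite,
$\|G\|_F\le4/\sqrt s$ and $\|G\|_{\op}\le4/s$; here we put $\ell=\log n$.
\end{itemize}

\begin{lemma}\label{lem:norm}
Let $(f_j)$ be a family of order $s$ and $p=2\lceil s\log n\rceil$. For a
universal $C_1\geq 1$, the test that rejects if $\|(f_j)\|_p\ge C_1\ell$ has size
at most $n^{-4}$. Its power is at least $1-C/\log n$ whenever
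$|\E f_j|\ge2C_1\ell$ for some $j$.
\end{lemma}

\begin{proof}
For independent standard normal or symmetric $\pm1$ variables, Khintchine's
inequality and the Hanson--Wright inequality \citep{rv} give
\[
\|w^\top y\|_{L^{2p}}\le C\sqrt p\|w\|_2,\qquad
\|y^\top Gy-\tr G\|_{L^{2p}}\le C(\sqrt p\|G\|_F+p\|G\|_{\op}).
\]
Thus $\|f_j\|_{L^{2p}}\le C_2\ell$ under $\P_0$, for some $C_2\ge1$. With
$C_1=e^3C_2$, the polynomial $F=\sum_j(f_j/(C_1\ell))^p$ satisfies
\begin{equation}\label{eq:F}
\|F\|_{L^2(\P_0)}\le n^{2s}e^{-3p}\le n^{-4}.
\end{equation}
The test rejects if $F\ge1$, so Markov's inequality bounds its size. Now let $y$
have mean $\theta$. A linear statistic has variance at most $16$. A quadratic one
has mean $\theta^\top G\theta$ and variance
$2\|G\|_F^2+4\|G\theta\|_2^2\le C(1+\theta^\top G\theta)$. Since
$\|(f_j)\|_p\ge\max_j|f_j|$, Chebyshev's inequality bounds the power.
\end{proof}

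The following are families of order $1$:
\begin{align*}
&\text{(F1)}\ \ \frac{\one^\top Y\one}{n},
&&\text{(F2)}\ \ \frac{\|Y\one\|_2^2-n(n-1)}{n^{3/2}},\\
&\text{(F3)}\ \ \frac{(Y\one)_i}{\sqrt n},\ i\in[n],
&&\text{(F4)}\ \ \frac{\|Y\|_F^2-n(n-1)}{n}.
\end{align*}
For (F2), note that the nonzero eigenvalues of $n^{3/2}G$ are $2n-2$, once, and
$n-2$, with multiplicity $n-1$. Under every relabeling of $\Theta$, the largest
absolute means in these families are $a_1$, $a_2^2$, $a_3$ and $a_4^2$.

Next let $S$, with $s=|S|$, attain $b_D>0$. Indexed by the injections
$\phi:S\to[n]$, the statistics
\[
\text{(F5)}\quad\frac{1}{\sqrt s\,\|\Theta_{SS}\|_F}
\sum_{i,j\in S}\Theta_{ij}Y_{\phi(i)\phi(j)}
\]
form a family of order $s$. Under $\Theta^\pi$, the member with
$\phi=\pi^{-1}|_S$ has mean $b_D$.

Finally let $S$ attain $g_D$ instead, and suppose that $g_D>b_D$. Put
$K=\Theta_{SS^c}\Theta_{SS^c}^\top$. Since $(\Theta^2)_{SS}=K+(\Theta_{SS})^2$ and
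$\|(\Theta_{SS})^2\|_F\le sb_D^2\le\sqrt{ns}\,b_D^2$, we have
\begin{equation}\label{eq:K}
\|K\|_F/\sqrt{ns}\ge g_D^2-b_D^2>0.
\end{equation}
With $H=K/\|K\|_F$ and $y_{\phi,k}=(Y_{\phi(i)k})_{i\in S}$, consider
\[
\text{(F6)}\quad\frac1{\sqrt{ns}}\sum_{k\notin\phi(S)}
\big(y_{\phi,k}^\top Hy_{\phi,k}-\tr H\big).
\]
Here $\|G\|_F\le s^{-1/2}$ and $\|G\|_{\op}\le(ns)^{-1/2}\le1/s$, so this is a
family of order $s$. The member with $\phi=\pi^{-1}|_S$ has mean
$\|K\|_F/\sqrt{ns}$. Scanning over sets of rows while aggregating over the columns
is an idea used for special signals by \cite{br} and \cite{ck}.

If one of $a_1,\dots,a_4,b_D$ is at least $\rho_D/2$, apply Lemma~\ref{lem:norm}
to the corresponding family among (F1)--(F5). Otherwise $g_D=\rho_D$, the mean in
(F6) is at least $3\rho_D^2/4$ by \eqref{eq:K}, and we apply the lemma to (F6). The
degree is at most $2p\le CD\log n$, and the sets $S$ and maps $\phi$ can be
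enumerated with $n^{O(D)}$ operations. For large $n$ the power is at least $1/2$,
so that $\bar\E_\Theta F\ge1/2$. Together with \eqref{eq:F}, this gives the bound
on the advantage. \qed

\subsection{Proof of Theorem~\ref{thm:planted}}

\textbf{Part 1.} Write $b=b_D$. As $\Theta$ is nonnegative, $a_2^2\le a_1a_3$ and
$a_4^2\le a_1b$. To bound $g_D$, fix $S$ with $s=|S|\le D$ and let
$v_k=(\Theta_{ik})_{i\in S}$, so that $(\Theta^2)_{SS}=\sum_kv_kv_k^\top$. Let $T$
consist of the $s$ indices with the largest $\|v_k\|_2$. By
Proposition~\ref{prop:mono}, $\sum_{k\in T}\|v_k\|_2^2\le2sb_{2D}^2\le8sb^2$. This
sum is also at most $na_4^2$, whence
\[
\Big\|\sum_{k\in T}v_kv_k^\top\Big\|_F\le\min(8sb^2,na_4^2)\le\sqrt{8ns}\,ba_4.
\]
For $k,l\notin T$ we have $0\le v_k^\top v_l\le8b^2$, and therefore
\[
\Big\|\sum_{k\notin T}v_kv_k^\top\Big\|_F^2=\sum_{k,l\notin T}(v_k^\top v_l)^2
\le8b^2\Big\|\sum_kv_k\Big\|_2^2\le8nsb^2a_3^2.
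\]
Thus $g_D^2\le\sqrt8\,b(a_3+a_4)$, and $\bar a_D\le C\max(a,a^{1/4}b^{3/4})$. If
$c$ is small enough, the assumptions give $\bar a_D\le\eta^{1/5}$. Part~1 of
Theorem~\ref{thm:main} then applies with $\eta^{1/5}$ in place of $\eta$.

\textbf{Part 2.} Let $\mu=\max(a_1,a_3,b_D)\ge\sqrt{\log n}$, and use the family
(F1), (F3) or (F5) that corresponds to the maximum. In each case its coefficient
vectors satisfy $\|w\|_\infty\le2b_2/(s\mu)$, where $s$ is the order of the
family. Moreover $b_2\le L\sqrt{2q}$ and $|Y_{ij}|\le q^{-1/2}$. By Bernstein's
inequality, under $\P_0$,
\[
\|w^\top y\|_{L^{2p}}\le C\big(\sqrt p\|w\|_2+p\|w\|_\infty q^{-1/2}\big)
\le CL\sqrt{\log n}.
\]
Under the alternative, $\Var(Y_{ij})\le2L$. The proof of Lemma~\ref{lem:norm} now
applies with constants depending on $L$. \qed

\subsection{Proof of Theorem~\ref{thm:sbm}}

The lower bounds were proved in Section~\ref{app:lower}. For the upper bound, the
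entries of $y$ are now $\pm1$. The size bound of Lemma~\ref{lem:norm} and its
power bound for linear families remain valid. For a quadratic statistic let
$G^\circ$ be the off-diagonal part of $G$, so that $f=y^\top G^\circ y$. With
$\mu=\theta^\top G\theta$ and $\mu_0=\sum_eG_{ee}\theta_e^2$, we have
$\E f=\mu-\mu_0$. Since $\|\theta\|_\infty\le1$ implies
$\|G^\circ\theta\|_2\le\|G\theta\|_2+\|G\|_F$, we also have
\[
\Var f\le2\|G\|_F^2+4\|G^\circ\theta\|_2^2\le C(1+\mu).
\]
So the power bound holds whenever $\mu_0\le\mu/2$ and $\mu\ge4C_1\log n$.

Write $\rho=\rho_n$ and recall that $a_4\le b_n$. There are four cases.
\begin{enumerate}
\item If $\max(a_1,a_3,b_n)\ge\rho/2$, use (F1), (F3) or (F5).
\item If $a_2\ge\rho/2$, use (F2). Here $\mu=a_2^2$ and
$\mu_0=a_4^2/\sqrt n\le\mu/2$ for $n\ge64$.
\item If $g_1\ge\rho/2$, let $i$ attain $g_1$ and let $j\ne i$ have the same label.
For $k\neq l$ put $T_{kl}=n^{-1/2}\sum_{h\ne k,l}Y_{kh}Y_{lh}$. At the positions of
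$i$ and $j$ this statistic has mean at least $g_1^2-1$ and variance at most $1$.
Under $\P_0$, Hoeffding's inequality shows that
$\max_{k\ne l}T_{kl}\le3\sqrt{\log n}$ with probability tending to $1$. Rejecting
above this value is consistent.
\item Otherwise $g_n=\rho$, and we use (F6). Here $\mu\ge3\rho^2/4$ and
$\mu_0=\sum_{i\in S}H_{ii}K_{ii}/\sqrt{ns}\le g_1^2\le\rho^2/4$. \qed
\end{enumerate}

\subsection{Proofs of Theorems~\ref{thm:dom} and~\ref{thm:price}}\label{app:adapt}

The test $\psi_n$ combines the tests of Lemma~\ref{lem:norm} for (F1)--(F4) and
for two further families of order $1$, namely
\[
(Y_{ij})_{i<j}\qquad\text{and}\qquad
\Big(\frac{\|Y_i\|_2^2-(n-1)}{\sqrt n}\Big)_{i\in[n]}.
\]
Their largest absolute means are $b_2$ and $g_1^2\ge g_2^2/\sqrt2$. Hence $\psi_n$
is consistent if $\rho_2\ge C_3\sqrt{\log n}$, for a universal $C_3$. The size and
the operation count are immediate. If $\Adv_D\ge1$, Part~1 of
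Theorem~\ref{thm:main} forces $\rho_D\ge c$, and so $\rho_2\ge c/\sqrt D$. This
proves Theorem~\ref{thm:dom}.

For Part~1 of Theorem~\ref{thm:price}, add to $\psi_n$, for every $s\in[n]$, the
test based on the family
\[
s^{-3/2}\big(\|Y_{SS}\|_F^2-s(s-1)\big),\qquad |S|=s,
\]
which has order $s$. The total size is at most $7n^{-3}$. Suppose that
$\rho_n\ge Cn^{1/6}\sqrt{\log n}$ with $C>C_3$. We may assume that
$\rho_2<C_3\sqrt{\log n}$, as $\psi_n$ covers the other case. For $|S|=s$,
\[
\|(\Theta^2)_{SS}\|_F\le\sum_{i\in S}\|\Theta_i\|_2^2
\le\min(na_4^2,s\sqrt n\,g_1^2)\le\sqrt{ns}\,n^{1/4}\rho_2^2.
\]
So $g_n\le n^{1/8}\rho_2$, and therefore $\rho_n=b_n$. If $S$ attains $b_n$, then
$sb_n^2\le na_4^2$ gives $s\le n^{2/3}$. One of the added statistics thus has mean
$b_n^2/\sqrt s\ge C^2\log n$, and Lemma~\ref{lem:norm} applies for large $C$.

For Part~2, let $s=\lfloor n^{2/3}\rfloor$ and $\beta=\delta n^{-1/6}$. Draw a
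uniform $s$-set $S$, and give each pair inside $S$ an independent value $\pm\beta$
with equal probabilities. Every realization has
$b_n\ge\beta\sqrt{s-1}\ge\delta n^{1/6}/2$. Let $Z$ be the size of the
intersection of two independent copies of $S$. Then $\E Z\le n^{1/3}$, and
$Z-\E Z$ is sub-Gaussian with variance proxy $s/4$ \citep{hoef}. The
$\chi^2$-divergence of the resulting mixture from $\P_0$, plus one, equals
\[
\E\cosh(\beta^2)^{\binom Z2}\le e^{\beta^4(\E Z)^2/2}\,
\E e^{\beta^4(Z-\E Z)^2/2}\le e^{\delta^4/2}(1-\delta^4/4)^{-1/2}\le1+2\delta^4.
\]
The total variation distance is hence at most $\delta^2$. So the average power of
$\varphi$ is at most $\E_0\varphi+\delta^2$, and some realization has the required
property. \qed

\section{Proof of the moment inequality}\label{app:moment}

\subsection{Auxiliary results}

Let $I,J$ be sets of the same size $N$. We identify a map $I\to J$ with its graph
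in $I\times J$, and call the graph of a partial injection a \emph{matching}. Let
$\sigma$ be a uniform bijection and $f$ a uniform map from $I$ to $J$, so that the
values of $f$ are independent. Let $M\subseteq f$ be the matching that keeps one
uniformly chosen preimage of each value of $f$. Independently of these, let
$(\eps_z)_{z\in I\times J}$ be independent symmetric signs. Put
$\xi_z=\one\{z\in\sigma\}-1/N$.

\begin{lemma}\label{lem:sym}
For all real $(A_z)_{z\in I\times J}$ and $m\ge1$,
\[
\Big\|\sum_z\xi_zA_z\Big\|_{L^m}\le8\Big\|\sum_{z\in M}\eps_zA_z\Big\|_{L^m}.
\]
\end{lemma}

\begin{proof}
Write $L(\sigma)=\sum_{z\in\sigma}A_z$. Let $\iota$ be an independent uniform
involution of $I$ with at most one fixed point. The conditional mean of
$L(\sigma)-L(\sigma\circ\iota)$ given $\sigma$ is $L-\E L$ if $N$ is odd, and
$\frac N{N-1}(L-\E L)$ if $N$ is even. By Jensen's inequality it suffices to bound
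$L(\sigma)-L(\sigma\circ\iota)$ for fixed $\iota$. If $(i_k\,j_k)$ are the
transpositions of $\iota$, this difference is $\sum_k\Delta_k$, where
\[
\Delta_k=A_{i_k,\sigma(i_k)}+A_{j_k,\sigma(j_k)}
-A_{i_k,\sigma(j_k)}-A_{j_k,\sigma(i_k)}.
\]
Composing $\sigma$ with $(i_k\,j_k)$ preserves its law and changes the sign of
$\Delta_k$ alone. We may therefore multiply the $\Delta_k$ by independent signs.
Each of the four resulting sums is distributed as a subsum of
$\sum_{z\in\sigma}\eps_zA_z$, and deleting terms with independent signs does not
increase an $L^m$ norm. Hence
$\|L-\E L\|_{L^m}\le4\|\sum_{z\in\sigma}\eps_zA_z\|_{L^m}$.

Now couple $\sigma$ with $M$ by completing $M$ uniformly to a bijection. The joint
law is invariant under permutations of $I$ and of $J$. Thus $\sigma$ is uniform,
and given $\sigma$ each of its points belongs to $M$ with probability
$\E|M|/N=1-(1-1/N)^N\ge1/2$. Another application of Jensen's inequality costs a
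factor $2$.
\end{proof}

The next lemma separates the bulk from the exceptional points. It uses
Theorem~3.1.1 of \cite{tal}: if $\P$ is a product measure, $\mathcal A$ is an
event and $r\ge2$ is an integer, then $\E\,r^{d(x)}\le\P(\mathcal A)^{-r}$, where
\[
d(x)=\min_{x^1,\dots,x^r\in\mathcal A}\#\{i:x_i\notin\{x_i^1,\dots,x_i^r\}\}.
\]

\begin{lemma}\label{lem:pin}
Let $\Phi\ge0$ be a monotone and subadditive function on the subsets of
$I\times J$, and let $r\ge2$ be an integer. There is a random set $R\subseteq M$
with
\[
\Phi(M\setminus R)\le r^2\,\E\Phi(f)\qquad\text{and}\qquad
\big\||R|\big\|_{L^t}\le\frac{4t}{\log r}\quad\text{for all }t\ge1.
\]
\end{lemma}

\begin{proof}
The event $\mathcal A=\{\Phi(f)\le r\,\E\Phi(f)\}$ has probability at least
$1-1/r$. Choose $f^1,\dots,f^r\in\mathcal A$ attaining $d(f)$, and let
$R=M\setminus\bigcup_lf^l$. Then
$\Phi(M\setminus R)\le\sum_l\Phi(f^l)\le r^2\,\E\Phi(f)$. Moreover
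$\E\,r^{|R|}\le(1-1/r)^{-r}\le4$. The moment bound follows from
$x^t\le t^te^x$ with $x=|R|\log r$.
\end{proof}

Take $r=2$ and cut $R$ into at most $1+|R|/m$ sets of size at most $m$. For every
integer $m\ge1$ this yields
\begin{equation}\label{eq:hj}
\|\Phi(M)\|_{L^m}\le C\Big(\E\Phi(f)+
\max_{R\text{ a matching},\,|R|\le m}\Phi(R)\Big).
\end{equation}
For a vector $u$, let $\|u\|_{[m]}$ be the largest Euclidean norm of at most $m$
of its coordinates.

\begin{lemma}\label{lem:lin}
For $u\in\R^I$, $v\in\R^J$ and integers $m\ge2$,
\[
\Big\|\sum_{i,k}\xi_{(i,k)}u_iv_k\Big\|_{L^m}\le
C\big(\sqrt{m/N}\,\|u\|_2\|v\|_2+\|u\|_{[m]}\|v\|_{[m]}\big).
\]
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:sym}, and then \eqref{eq:hj} with
$\Phi(S)=\|\sum_{(i,k)\in S}\eps_{(i,k)}u_iv_k\|_{L^m(\eps)}$. Khintchine's
inequality gives $\E\Phi(f)\le\sqrt{m/N}\|u\|_2\|v\|_2$. On a matching of size at
most $m$, the Cauchy--Schwarz inequality gives
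$\Phi\le\|u\|_{[m]}\|v\|_{[m]}$.
\end{proof}

\subsection{The bilinear term}

Now let $I,J\subseteq[n]$ have size $N\in[n/4,3n/4]$, and let $N'=n-N$. Let
$f',M',\eps',\xi'$ be independent counterparts of $f,M,\eps,\xi$ for the pair
$I^c,J^c$. Put $B=\Theta_{II^c}$ and $B'=\Theta_{JJ^c}$, and define
\[
U(z,w)=B_{ij}B'_{kl}\qquad\text{for }z=(i,k)\in I\times J,\quad
w=(j,l)\in I^c\times J^c.
\]

\begin{lemma}\label{lem:bil}
Let $\Theta\ne0$ and $W=\sum_{z,w}\xi_z\xi'_wU(z,w)$. Then
$\|W\|_{L^2}\le Ca_4^2$. For $D\ge2$, $\lambda\ge1$ and integers
$2\le m\le6\lambda D$,
\[
\|W\|_{L^m}\le Cm\big(e^{3\lambda}\bar a_D^2+b_D^2/\lambda\big).
\]
\end{lemma}

\begin{proof}
For $S\subseteq I\times J$ and $S'\subseteq I^c\times J^c$ put
\[
\Phi(S,S')=\Big\|\sum_{z\in S,\,w\in S'}\eps_z\eps'_wU(z,w)\Big\|_{L^m(\eps,\eps')}.
\]
This function is monotone and subadditive in each argument. Two conditional
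applications of Lemma~\ref{lem:sym} give $\|W\|_{L^m}\le64\|\Phi(M,M')\|_{L^m}$.

\textbf{Step 1: both arguments in the bulk.} Khintchine's inequality, applied in
each index, gives $\Phi(S,S')^2\le m^2\sum_{S\times S'}U^2$. Hence
\begin{equation}\label{eq:s1}
\|\Phi(f,f')\|_{L^2}\le\frac{m\|B\|_F\|B'\|_F}{\sqrt{NN'}}\le4ma_4^2.
\end{equation}
For $m=2$ this proves the first claim.

\textbf{Step 2: one argument in the bulk.} Let $\Phi_1(S)=\E\Phi(S,f')$. We show
that
\begin{equation}\label{eq:s2}
\Phi_1(R)\le Cmg_m^2\qquad\text{for every matching $R$ with }|R|\le m.
\end{equation}
For $x\in[-1,1]^R$ and $j\in I^c$ put
$A_j(x)=\sum_{z\in R}x_zU(z,(j,f'(j)))$. These processes are independent over $j$.
Let $t=g_m^2>0$ and $h(u)=\min(u^2,t|u|)$. Denote by $(\zeta_j)$ further
independent signs. For real numbers $A_j$,
\[
\Big\|\sum_j\zeta_jA_j\Big\|_{L^m}\le\sum_{|A_j|>t}|A_j|
+\Big(m\sum_{|A_j|\le t}A_j^2\Big)^{1/2}\le mt+\frac1t\sum_jh(A_j).
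\]
Conditioning on $(\eps_z)_{z\in R}$, we obtain
$\Phi_1(R)\le mt+t^{-1}\E\sup_x\sum_jh(A_j(x))$. The function $h$ is
$2t$-Lipschitz and satisfies $0\le h(u)\le u^2$. Symmetrization and the
contraction principle \citep[Theorem~4.12]{lt} therefore give
\begin{equation}\label{eq:contr}
\E\sup_x\sum_jh(A_j(x))\le\sup_x\E\sum_jA_j(x)^2
+Ct\,\E\sup_x\Big|\sum_j\zeta_jA_j(x)\Big|.
\end{equation}
The last expectation equals
\[
\sum_{z\in R}\E\Big|\sum_j\zeta_jU(z,(j,f'(j)))\Big|
\le\sum_{(i,k)\in R}\frac{\|B_i\|_2\|B'_k\|_2}{\sqrt{N'}}\le2mg_1^2\le2mt.
\]
For the other term in \eqref{eq:contr}, let $T\subseteq I$ and $T'\subseteq J$ be
the two projections of $R$. As $R$ is a bijection between them, the
Cauchy--Schwarz inequality yields
\begin{align*}
\E\sum_jA_j(x)^2&=\frac1{N'}\sum_{(i,k),(i',k')\in R}
x_{(i,k)}x_{(i',k')}(BB^\top)_{ii'}(B'B'^\top)_{kk'}\\
&\le\frac4n\|(BB^\top)_{TT}\|_F\|(B'B'^\top)_{T'T'}\|_F\le4mt^2.
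\end{align*}
In the last step we used that $0\preceq(BB^\top)_{TT}\preceq(\Theta^2)_{TT}$, so
that $\|(BB^\top)_{TT}\|_F\le\sqrt{nm}\,g_m^2$, and likewise for $B'$. This proves
\eqref{eq:s2}.

The function $\Phi_1$ is monotone and subadditive, so \eqref{eq:hj} applies to it.
With \eqref{eq:s1}, \eqref{eq:s2} and Proposition~\ref{prop:mono}, we find
\begin{equation}\label{eq:s2b}
\|\Phi_1(M)\|_{L^m}\le Cm(a_4^2+g_m^2)\le Cm\sqrt\lambda\,\bar a_D^2.
\end{equation}
By symmetry the same bound holds for $\Phi_2(M')$, where
$\Phi_2(S')=\E\Phi(f,S')$.

\textbf{Step 3: removing the exceptional points.} Let $r=\lceil e^\lambda\rceil$.
Given $(f',M')$, apply Lemma~\ref{lem:pin} to $\Phi(\cdot,M')$ to obtain
$R\subseteq M$. Given $(f,M)$, apply it to $\Phi(M,\cdot)$ to obtain
$R'\subseteq M'$. By monotonicity and subadditivity,
\begin{align}
\Phi(M,M')&\le\Phi(M,M'\setminus R')+\Phi(M\setminus R,M')+\Phi(R,R')\notag\\
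&\le r^2\Phi_1(M)+r^2\Phi_2(M')+\Phi(R,R').\label{eq:s3}
\end{align}
By \eqref{eq:s2b}, the first two terms have $L^m$ norm at most
$Cme^{3\lambda}\bar a_D^2$.

\textbf{Step 4: both arguments exceptional.} Let $u=|R|+|R'|$. Since $R$ and $R'$
are matchings, the sum $\sum_{R\times R'}|B_{ij}B'_{kl}|$ uses each entry of $B$
and of $B'$ at most once. The entries used lie in two principal submatrices of
$\Theta$ of size $u$. The Cauchy--Schwarz inequality and
Proposition~\ref{prop:mono} give
\[
\Phi(R,R')\le u(1+2u/D)\,b_D^2.
\]
By Lemma~\ref{lem:pin}, $\|u\|_{L^m}\le8m/\lambda$ and
$\|u\|_{L^{2m}}\le16m/\lambda$. As $m\le6\lambda D$, it follows that
$\|\Phi(R,R')\|_{L^m}\le Cmb_D^2/\lambda$. Inserting this in \eqref{eq:s3}
completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:moment}}

We may assume that $\Theta\ne0$ and, by homogeneity, that $\bar a_D=1$. Then
$|X|\le\|\Theta\|_F^2/2\le n/2$. This proves both claims if $n<8$, and the first
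one if $m\ge n$. Since $\|X\|_{L^1}\le\|X\|_{L^2}$, it remains to treat $n\ge8$
and $2\le m<n$.

Let $e\in\{\pm1\}^n$ be independent of $\pi$ and uniform, conditioned on the event
that $I=\{i:e_i=1\}$ has size in $[n/4,3n/4]$. By Chebyshev's inequality this
event has probability at least $1/2$. Every pair of vertices is separated by $I$
with the same probability, which is at least $3/8$. Hence, by Jensen's inequality,
\begin{equation}\label{eq:dec}
\|X\|_{L^m}\le\tfrac83\|X_I\|_{L^m},\qquad
X_I=\sum_{i\in I,\,j\notin I}\Theta_{ij}\Theta_{\pi(i)\pi(j)}.
\end{equation}
The set $J=\pi(I)$ has the same law as $I$. Given $I$ and $J$, the restrictions of
$\pi$ to $I$ and to $I^c$ are independent uniform bijections onto $J$ and $J^c$.
In the notation of Lemma~\ref{lem:bil},
\begin{align}
X_I={}&\frac{(\one^\top B\one)(\one^\top B'\one)}{NN'}
+\frac1{N'}\sum_{i,k}\xi_{(i,k)}(B\one)_i(B'\one)_k\notag\\
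&+\frac1N\sum_{j,l}\xi'_{(j,l)}(B^\top\one)_j(B'^\top\one)_l+W.\label{eq:split}
\end{align}

Put $V_I=1+\|\Theta e\|_2/\sqrt{mn}$, and define $V_J$ in the same way. Without
the conditioning on $|I|$, the inequalities of Minkowski and Khintchine give
\[
\big\|\|\Theta e\|_2\big\|_{L^{2m}}^2\le
\sum_i\|(\Theta e)_i\|_{L^{2m}}^2\le2m\|\Theta\|_F^2\le2mn.
\]
The conditioning costs at most a factor $2$, so $\|V_I\|_{L^{2m}}\le C$. The
vectors $B\one$ and $B^\top\one$ are subvectors of $(\Theta\one-\Theta e)/2$ and
$(\Theta\one+\Theta e)/2$. Since $a_2,a_3\le1$ and $m\le n$, each of these two
vectors $u$ satisfies
\[
\|u\|_2\le m^{1/4}n^{3/4}V_I,\qquad\|u\|_{[m]}\le\sqrt{mn}\,V_I.
\]
Moreover $\one^\top B\one=(\one^\top\Theta\one-e^\top\Theta e)/4$, and so
$|\one^\top B\one|\le\sqrt m\,nV_I$. The same bounds hold for $B'$, with $V_J$ in
place of $V_I$.

Given $I$ and $J$, these bounds and Lemma~\ref{lem:lin} show that each of the
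first three terms in \eqref{eq:split} has $L^m$ norm at most $CmV_IV_J$.
Unconditionally their norms are at most $Cm$, because $\|V_IV_J\|_{L^m}\le C$.
Lemma~\ref{lem:bil} bounds the last term uniformly in $I$ and $J$. Together with
\eqref{eq:dec}, this proves the first claim. The second follows by taking $m=2$
and using $\|W\|_{L^2}\le Ca_4^2$. \qed

\end{document}
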